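\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Riemann's function and closed polygons]{Riemann's function and the binormal flow\\ of closed polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the binormal flow extends by continuity, for all times, to every closed polygon without cusps. For the regular polygon with $M\ge3$ sides we prove the behavior predicted by de la Hoz and Vega. The solution is a polygon at rational times, and it is periodic in time up to an explicit translation. For each fixed $M$, the trajectory of a corner has at every time the same H\"older exponent as Riemann's non-differentiable function, and it satisfies the multifractal formalism of Frisch and Parisi. As $M\to\infty$ the rescaled trajectory converges to Riemann's function with error $O(1/M)$.
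\end{abstract}
\maketitle

\section{Introduction}
Riemann's function is known to appear as a limit of smooth trajectories of the binormal flow. In this article we prove that the flow itself has multifractal trajectories: those of the corners of a closed regular polygon.

\subsection{Riemann's function and its spectrum of singularities}
We use Riemann's function in the complex form
$$\mathfrak R(t)=\sum_{k\in\Z}\frac{e^{itk^2}-1}{ik^2},$$
where the term $k=0$ is $t$. The H\"older exponent of a function $f$ at $t_0$ is the supremum of the $s$ such that $f(t)-P(t)=O(|t-t_0|^s)$ for some polynomial $P$. The spectrum $d_f(H)$ is the Hausdorff dimension of the set where this exponent equals $H$.

For an irrational $\omega$ with convergents $a_j/q_j$, write $|\omega-a_j/q_j|=q_j^{-\tau_j}$, and let $\tau(\omega)$ be the upper limit of $\tau_j$ over the $j$ for which $a_jq_j$ is even. Fractions are always irreducible. Set
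\begin{equation}\label{H}
H(\omega)=\begin{cases}\frac12+\frac1{2\tau(\omega)},&\omega\notin\mathbb Q,\\ \frac12,&\omega=a/q,\ aq\text{ even},\\ \frac32,&\omega=a/q,\ aq\text{ odd}.\end{cases}
\end{equation}
By the work of Hardy, Gerver, Duistermaat and Jaffard \cite{Ha,Ge,Du,Ja}, $H(\omega)$ is the H\"older exponent of $\mathfrak R$ at $\pi\omega$. Jaffard \cite{Ja} proved that
\begin{equation}\label{spec}
\dim\{\omega:H(\omega)=H\}=4H-2,\qquad \tfrac12\le H\le\tfrac34.
\end{equation}
He also showed that in this range Riemann's function obeys the formula of Frisch and Parisi \cite{FP},
\begin{equation}\label{FP}
d_f(H)=\inf_{p>0}\,(Hp-\eta_f(p)+1),\qquad \eta_f(p)=\sup\{s: f\in B^{s/p}_{p,\infty}\text{ locally}\}.
\end{equation}

\subsection{Polygonal vortex filaments}
The binormal flow
\begin{equation}\label{BF}
\chi_t=\chi_x\wedge\chi_{xx},\qquad T:=\chi_x\in\mathbb S^2,
\end{equation}
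is the classical model for a vortex filament. Smooth closed curves give unique global smooth solutions; see \cite{JS1} and its references. Jerrard and Smets \cite{JS2} introduced a weak formulation, which for a closed curve reads
\begin{equation}\label{weak}
\frac d{dt}\oint F(\chi)\cdot T\,dx=-\oint D(\operatorname{curl}F)(\chi):T\otimes T\,dx,\qquad F\in C_c^\infty(\R^3,\R^3).
\end{equation}
They obtained global generalized solutions for rough data, but uniqueness only when a smooth solution exists.

De la Hoz and Vega \cite{HV1} studied the regular polygon with $M$ sides. Assuming uniqueness, they deduced from the Galilean symmetry that the solution is a polygon at rational times. They conjectured a formula for its angles, which Chamizo and de la Hoz \cite{CH} proved for this formal solution. The mean speed of the polygon was predicted in \cite{HV2}. In \cite{HV1} they also observed numerically that the trajectory of a corner approaches Riemann's function as $M\to\infty$. They asked whether it is multifractal for fixed $M$, and with which spectrum. Helical polygons were considered in \cite{HKV}.

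The closest rigorous result is due to Banica and Vega \cite{BV2}. Building on \cite{BV1}, they treat polygonal lines with finitely many small corners and torsion in $\pi\mathbb Q$, which end in two half-lines. On a short time interval they prove that the rescaled trajectory of a corner converges to Riemann's function, or to a variant of it. Their trajectories are smooth for $t\neq0$, and only the limit is multifractal. The limits corresponding to other points of the curve are analyzed by Banica, Eceizabarrena, Nahmod and Vega in \cite{BENV}. See \cite{BLTV} for rough infinite curves and \cite{DMV} for a recent survey.

\subsection{Presentation of the results}
The first theorem gives a meaning to the evolution of a closed polygon.

\begin{theorem}\label{th1}
Let $\chi_0$ be a closed polygon of length $\ell$, parametrized by arclength, whose turning angles are less than $\pi$. There is a family $\chi\in C(\R;H^1(\R/\ell\Z))$ of curves parametrized by arclength, with $\chi(0)=\chi_0$, which satisfies \eqref{weak} and has the following property. If $\chi_n$ are smooth closed solutions of \eqref{BF} of length $\ell$ and $\chi_n(0)\to\chi_0$ uniformly, then there are continuous functions $s_n$ such that
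$$\chi_n(t,\cdot+s_n(t))\longrightarrow\chi(t)\quad\text{in }H^1(\R/\ell\Z),\text{ locally uniformly in }t\in\R.$$
\end{theorem}

Shifts of the parameter are needed even when the limit is a circle \cite{JS1}.

Now let $M\ge3$ and $\theta=2\pi/M$. Consider the regular polygon which has a vertex at the origin for $x=0$ and whose tangent is
$$T_0(x)=\big(\cos(j+\tfrac12)\theta,\ \sin(j+\tfrac12)\theta,\ 0\big),\qquad j<x<j+1.$$
It has two symmetries. The shift $x\mapsto x+1$ acts as the rotation by $\theta$ about its axis, and $x\mapsto-x$ acts as the reflection in the plane orthogonal to $(1,0,0)$. A \emph{symmetric approximation} is a sequence of smooth solutions of length $M$ whose initial data have these two symmetries and converge uniformly to the polygon. One obtains such data by rounding the corners and dilating. Our main result is the following.

\begin{theorem}\label{th2} Let $M\ge3$.

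\noindent{\rm(i)} All symmetric approximations converge in the sense of Theorem \ref{th1}, with $s_n=0$, to the same solution $X_M$.

\noindent{\rm(ii)} If $4\pi t=a/q$, then $X_M(t)$ is a polygon with $Mq$ equal sides, whose vertices are at $x\in\frac a2+\frac1q\Z$. Its turning angles are all equal to the angle $\theta_q$ given by
$$\cos^q(\theta_q/2)=\cos(\pi/M).$$
Moreover, for all $t$ and $x$,
$$X_M(t+\tfrac1{2\pi},x)=X_M(t,x)+\tfrac1{2\pi}(0,0,c_M),\qquad c_M=-\frac{4\log\cos(\pi/M)}{\tan(\pi/M)}.$$

\noindent{\rm(iii)} At every $t\in\R$, the trajectory $z(t)=X_M(t,0)$ has H\"older exponent $H(4\pi t)$. Consequently $d_z(H)=4H-2$ on $[\frac12,\frac34]$. Furthermore $\eta_z(p)=\min(\frac{3p}4,1+\frac p2)$, so that \eqref{FP} holds on this interval.

\noindent{\rm(iv)} For $\mu\in\R$ let $X_M^\mu$ be the Galilean transform of $X_M$ defined in \eqref{helix}. It is a limit of smooth solutions, and it starts from the helical polygon with unit sides, turning angle $\theta$ and torsion angle $\mu$. Also $X^0_M=X_M$. As $M\to\infty$, locally uniformly in $(\mu,t,x)\in\R^3$,
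$$\frac M{2\pi}\big(X^\mu_M(t,x)-X_M^\mu(0,x)\big)=\big(0,\Im\mathfrak R_\mu(t,x),\Re\mathfrak R_\mu(t,x)\big)+O\Big(\frac1M\Big),$$
where
$$\mathfrak R_\mu(t,x)=\sum_{k\in\Z}e^{i(2\pi k-\mu)x}\,\frac{e^{i(2\pi k-\mu)^2t}-1}{i(2\pi k-\mu)^2}.$$
In particular $\mathfrak R_0(t,0)=\mathfrak R(4\pi^2t)/4\pi^2$.
\end{theorem}

After rescaling to length $2\pi$, part (ii) gives the values predicted in \cite{HV1,HV2}. Part (iii) answers the two questions of \cite{HV1} recalled above. Part (iv) gives the convergence of \cite{BV2} for the regular polygons themselves, on any bounded time interval, for any real torsion and with a rate. We do not claim uniqueness among all solutions of \eqref{weak}. Nor do we prove the analogue of (iii) for general $x$ or $\mu$.

The proofs use the Lax pair of \eqref{BF} \cite{Ta}, Sym's formula \cite{Sym}, and Floquet theory, which was applied to closed filaments for instance in \cite{GS}. We characterize the solution of the Lax pair by its growth in the spectral parameter, in the manner of Baker--Akhiezer functions \cite{Kr}. The main new ingredient is Lemma \ref{key}, which controls this growth without any bound on the curvature. It rests on the same integration by parts as \eqref{weak}. Getting compactness from conserved quantities at large imaginary spectral parameter is an idea that we take from \cite{KV}. Once uniqueness is known, the Galilean symmetry of \cite{HV1} becomes rigorous. It leads to a nonlinear version of Weyl's bound for quadratic exponential sums, from which the H\"older exponents follow by continued fractions, as in \cite{Ja,BV2}.

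In \S\ref{s2} we prove the growth estimate and the uniqueness lemma, and in \S\ref{s3} we deduce Theorem \ref{th1}. Parts (i) and (ii) of Theorem \ref{th2} are proved in \S\ref{s4}, part (iii) in \S\ref{s5}, and part (iv) in \S\ref{s6}.

\section{Estimates for the Floquet solutions}\label{s2}

\subsection{The linear system}
We identify $v\in\R^3$ with the matrix $v_1e_1+v_2e_2+v_3e_3$, where
$$e_1=\begin{pmatrix}-i&0\\0&i\end{pmatrix},\qquad e_2=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad e_3=\begin{pmatrix}0&i\\i&0\end{pmatrix}.$$
Then $vv'=-v\cdot v'+v\wedge v'$. If $|v|=1$, conjugation by $e^{\phi v/2}$ is the rotation by $\phi$ about $v$, and $\Pi_v=\frac12(1+iv)$ is an orthogonal projection. We write $\|Z\|$ for the operator norm of a matrix, and $Z_\parallel$, $Z_\perp$ for its diagonal and off-diagonal parts. Throughout, $\lambda=\alpha+i\beta$.

Fix $r\in SU(2)$. We consider curves such that
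\begin{equation}\label{twist}
T(x+1)=rT(x)r^{-1}.
\end{equation}
For a smooth solution of \eqref{BF} satisfying \eqref{twist}, the system
\begin{equation}\label{Lax}
\Phi_x=\tfrac\lambda2\Phi T,\qquad \Phi_t=\tfrac12\Phi(\lambda^2T+\lambda\chi_t),\qquad\Phi(0,0,\lambda)=1
\end{equation}
is compatible. Its solution is entire in $\lambda$, has determinant $1$, and is unitary for real $\lambda$. At $\lambda=0$ we have $\Phi=1$ and $2\Phi_\lambda=\chi-\chi(0,0)$. By \eqref{twist},
$$\Phi(t,x+1,\lambda)r=L(\lambda)\Phi(t,x,\lambda),\qquad L(\lambda):=\Phi(0,1,\lambda)r.$$
The matrix $L$ is defined for any initial curve parametrized by arclength. Let $e^{\pm\gamma(\lambda)}$, $\gamma\geq0$, be the moduli of its eigenvalues.

A \emph{Floquet solution} is a row $w=w_0\Phi$ with $|w_0|=1$ and $w_0L=\nu w_0$. It is \emph{dominant} if $|\nu|>1$. Put $\rho=\log|w|$, and define $N\in\mathbb S^2$ by $w^*w=|w|^2\Pi_N$. Then $N$ satisfies \eqref{twist}. With $u=N\cdot T$, the system \eqref{Lax} gives
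\begin{equation}\label{N}
N_x=\alpha N\wedge T+\beta(T-uN),\qquad \rho_x=\tfrac\beta2u,\qquad\rho_t=\alpha\beta u+\tfrac\beta2N\cdot\chi_t.
\end{equation}
For $\alpha=0$ the first equation is the bicycle equation of \cite{BLPT}. For $\beta\ne0$ set $Y=2\rho/\beta$. The quantities
\begin{equation}\label{delta}
\bar u=\int_0^1u\,dx=\frac{2\log|\nu|}\beta,\qquad\delta=1-\bar u=\frac12\int_0^1|T-N|^2dx
\end{equation}
do not depend on $t$. For a dominant solution with $\beta>0$ we also put $y=Y/\bar u=\rho/\gamma$.

In the next lemma, primes refer to a second Floquet solution, and $[f]=f(t,x)-f(t_0,x_0)$.

\begin{lemma}\label{key}
Let $\chi$ be a smooth solution, let $\beta,\beta'\neq0$, and assume $\delta'\le\frac12$. For all $(t,x)$, $(t_0,x_0)$ and $h=t-t_0$,
\begin{equation}\label{key1}
\big|[\bar u'Y-\bar uY']-2(\alpha-\alpha')\bar u\bar u'h\big|\le C(\delta+\delta')+C|h|\,(|\alpha-\alpha'|+|\beta|+|\beta'|)\sqrt{\delta\delta'},
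\end{equation}
with $C$ absolute. In particular, if also $\beta,\beta'>0$ and $\delta\le\frac12$, then
\begin{equation}\label{key2}
\big|[y-y']-2(\alpha-\alpha')h\big|\le C(\delta+\delta')+C|h|\,|\lambda-\overline{\lambda'}|\sqrt{\delta\delta'}.
\end{equation}
\end{lemma}

\begin{proof}
The function $D=\bar u'Y-\bar uY'$ is $1$-periodic in $x$. Since $\int_0^1|u-\bar u|\le2\delta$, we have $\int_0^1|D_x|\le2(\delta+\delta')$. Hence $J(t)=\int_0^1DY'_x\,dx$ differs from $\bar u'D(t,x)$ by at most $2(\delta+\delta')$, for every $x$. As $Y'_t$ is periodic,
$$\frac{dJ}{dt}=\int_0^1(D_tY'_x-D_xY'_t)\,dx=\bar u'\int_0^1(Y_tY'_x-Y_xY'_t)\,dx.$$
By \eqref{N} and the identity $\chi_t\wedge T=T_x$,
$$Y_tY'_x-Y_xY'_t=2(\alpha-\alpha')uu'+(N\wedge N')\cdot T_x.$$
We integrate the last term by parts and use \eqref{N} again:
$$\int_0^1(N\wedge N')\cdot T_x=\int_0^1\Big((\alpha'-\alpha)(N\wedge T)\cdot(N'\wedge T)+(\beta u+\beta'u')\det(N,N',T)\Big).$$
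Both $|(N\wedge T)\cdot(N'\wedge T)|$ and $|\det(N,N',T)|$ are at most $|T-N||T-N'|$, whose integral is at most $2\sqrt{\delta\delta'}$. Also $0\le1-u\le|T-N|$, so $|\int_0^1uu'-\bar u\bar u'|\le2\sqrt{\delta\delta'}$. Integrating in time and dividing by $\bar u'\geq\frac12$ gives \eqref{key1}.
\end{proof}

\subsection{Frames}
Fix a curve $\chi_0$ satisfying \eqref{twist}. Assume that for some $A>0$ its matrix $L$ satisfies
\begin{equation}\label{A}
\gamma(\lambda)\ge\tfrac\beta2-A,\qquad\beta\ge0.
\end{equation}
This is true for polygonal lines whose turning angles $\vartheta_1,\dots,\vartheta_m$ over one period are less than $\pi$. Indeed, a side of length $l$ and direction $v$ contributes to $L$ the factor $e^{-i\lambda l/2}\Pi_v+e^{i\lambda l/2}\Pi_{-v}$. Unit vectors in the ranges of two consecutive $\Pi_v$ have a scalar product of modulus $\cos(\vartheta_j/2)$. Thus, uniformly in $\alpha$,
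\begin{equation}\label{prod}
e^{-\beta/2}|\tr L(\lambda)|\longrightarrow\prod_j\cos(\vartheta_j/2)\qquad\text{as }\beta\to+\infty.
\end{equation}

Put $\beta_0=4A+1$ and $\U=\{\beta\ge\beta_0\}$. On $\U$ we have $\delta(\lambda):=1-2\gamma/\beta\le2A/\beta<\frac12$. Where $\gamma>0$, let $P_\pm(\lambda)$ be the spectral projections of $L$ for the eigenvalues of modulus $e^{\pm\gamma}$. They are holomorphic.

A \emph{frame} is a function $\Psi(x,\lambda)\in SL_2(\mathbb C)$ with the following two properties.
\begin{itemize}
\item $\Psi_x=\frac\lambda2\Psi T$ for a measurable $T:\R\to\mathbb S^2$, and $\Psi(x+1,\lambda)r=L(\lambda)\Psi(x,\lambda)$.
\item $\Psi(0,\cdot)$ is entire of finite order and unitary on the real axis, and $\Psi(0,0)=1$.
\end{itemize}
Note that $\Psi(x,\bar\lambda)^*=\Psi(x,\lambda)^{-1}$. We attach to a frame the functions $\rho$, $N$ and $y$ of its dominant Floquet solution, so that $e^\rho=\|P_+\Psi\|/\|P_+\|$. The identities \eqref{delta} and the $x$-equations in \eqref{N} still hold. We call $\Psi$ a \emph{$t$-frame} if
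\begin{equation}\label{tframe}
y(0,\lambda)=2\alpha t+O(|\lambda|^{1/2})\quad\text{on }\U.
\end{equation}

\begin{lemma}\label{frames}
Let $\Psi$ and $\tilde\Psi$ be frames. At every $\lambda$ with $\gamma>\beta/4>0$ we have
\begin{gather}
|y(x,\lambda)-y(0,\lambda)-x|\le4\delta,\label{Fa}\\
1\le\|\Psi^{-1}P_\pm\Psi\|\le\frac{\sinh(\beta/2)}{\sinh\gamma},\qquad\|P_+\Psi\|\,\|P_-\Psi\|=\|P_+\|\,\|\Psi^{-1}P_+\Psi\|.\label{Fb}
\end{gather}
On $\U$, with errors bounded in terms of $A$,
\begin{equation}\label{Fc}
\log\|P_\pm\Psi\|=\pm\rho+O(1),\qquad\log\|\tilde\Psi^{-1}P_\pm\Psi\|=\pm(\rho-\tilde\rho)+O(1).
\end{equation}
In the interior of $\U$, $\rho(x,\cdot)$ is the sum of a harmonic function and a bounded one.
\end{lemma}

\begin{proof}
The function $y-x$ is periodic with derivative $(u-\bar u)/\bar u$, which gives \eqref{Fa}.

The matrix $\Psi^{-1}L\Psi=\Psi(x)^{-1}\Psi(x+1)r$ has norm at most $e^{\beta/2}$. Write it in triangular form in an orthonormal basis, with diagonal $(\nu,\nu^{-1})$ and corner entry $b$. Its Hilbert--Schmidt norm gives $|b|^2\le4\sinh^2(\beta/2)-4\sinh^2\gamma$. Its spectral projections have squared norm $1+|b|^2/|\nu-\nu^{-1}|^2$, and $|\nu-\nu^{-1}|\ge2\sinh\gamma$. This proves the inequalities in \eqref{Fb}. They hold for $P_\pm$ too, by taking the frame of $\chi_0$ at $x=0$.

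Since $P_\pm$ has rank one, and taking the adjugate preserves the norm,
$$\|P_\pm\|\,\|\tilde\Psi^{-1}P_\pm\Psi\|=\|\tilde\Psi^{-1}P_\pm\|\,\|P_\pm\Psi\|=\|P_\mp\tilde\Psi\|\,\|P_\pm\Psi\|.$$
The identity in \eqref{Fb} follows, and then \eqref{Fc}.

Finally, the functions $f_\pm=\log\|P_\pm\Psi\|$ are subharmonic and $|f_++f_-|\le C$. So $f_+$ lies below the superharmonic function $C-f_-$. Its least harmonic majorant therefore lies between $f_+$ and $f_++2C$.
\end{proof}

\begin{lemma}\label{unique}
Two $t$-frames differ by a translation in $x$.
\end{lemma}

\begin{proof}
At $x=0$ we have $\rho-\tilde\rho=f+O(1)$, with $f$ harmonic and $f=O(\beta|\lambda|^{1/2})$. On the half-plane $\beta\ge\beta_0+1$, subtract from $f$ the Poisson integral of its boundary values, which is $O(|\lambda|^{1/2})$. The difference extends by reflection to an odd harmonic function on the plane, of growth $O(|\lambda|^{3/2})$. It is therefore linear, and
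$$\rho-\tilde\rho=\sigma\beta+O(|\lambda|^{1/2})\quad\text{for some }\sigma\in\R.$$
By \eqref{Fa} and \eqref{A}, after replacing $\tilde\Psi$ by $\tilde\Psi(\cdot+2\sigma,\cdot)$ we have $\rho-\tilde\rho=O(|\lambda|^{1/2})$ for every $x$.

Fix $x$ and let $K=\tilde\Psi^{-1}\Psi$. By \eqref{Fc} and the symmetry $\lambda\mapsto\bar\lambda$, we have $\log\|K\|\le C|\lambda|^{1/2}$ for $|\beta|\ge\beta_0+1$. Since $K$ has finite order, the Phragm\'en--Lindel\"of principle in the remaining strip shows that $K$ has exponential type zero. It is bounded on $\R$, so it is constant, and $K(0)=1$.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{s3}

Let $\chi_0$ satisfy \eqref{twist} and \eqref{A}. Let $\chi_n$ be smooth solutions satisfying \eqref{twist}, with $\chi_n(0)\to\chi_0$ locally uniformly. We index by $n$ the objects attached to $\chi_n$. All the curves are parametrized by arclength, so $T_n(0)\to T_0$ in $L^2_{loc}$, and $L_n\to L$ locally uniformly. Thus for each fixed $\lambda\in\U$ we have $\delta_n(\lambda)<\frac12$ for large $n$. The proofs of \eqref{Fa} and \eqref{Fb} then apply to $\Phi_n$.

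\begin{prop}\label{compact}
Let $t_n\to t$, and let $s_n\in\R$ be such that $y_n(t_n,s_n,i\beta_0)$ is bounded. Along a subsequence, $\Psi_n(x,\lambda)=\Phi_n(t_n,x+s_n,\lambda)$ converges locally uniformly to a $t$-frame, and $T_n(t_n,\cdot+s_n)$ converges in $L^2_{loc}$.
\end{prop}

\begin{proof}
Apply \eqref{key1} between $(0,0)$ and $(t_n,s_n)$, with an arbitrary Floquet solution $w$ and the dominant solution $w'$ at $\lambda'=i\beta_0$. We get $|Y|\le C(1+|\lambda|)$. Hence, for every $\lambda$ and every left eigenvector $w_0$ of $L_n(\lambda)$,
$$|w_0\Psi_n(0,\lambda)|\le e^{C(1+|\lambda|^2)}|w_0|.$$
Let $\nu^{\pm1}$ be the eigenvalues of $L_n$. The nonzero rows of $L_n-\nu^{\pm1}$ are left eigenvectors, and the difference of these two matrices is the scalar $\nu-\nu^{-1}$. Therefore
$$|(\tr L_n)^2-4|\,\|\Psi_n(0,\lambda)\|\le e^{C(1+|\lambda|^2)}.$$
By \eqref{A}, $(\tr L)^2-4$ is not identically zero. The maximum principle, on circles avoiding its zeros, shows that $\Psi_n(0,\cdot)$ is locally bounded.

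Along a subsequence, $\Psi_n$ converges locally uniformly to some $\Psi$, and $T_n(t_n,\cdot+s_n)$ converges weakly to some $T$ with $|T|\le1$. The entire function $\Psi(0,\cdot)$ is a quotient of entire functions of order at most $2$, so it has finite order. Both equations in the definition of a frame pass to the limit. They imply $\gamma\le\frac\beta2\int_0^1|T|$ for $\beta>0$. By \eqref{A} this forces $|T|=1$ almost everywhere. Hence the convergence of the tangents is strong, and $\Psi$ is a frame.

Passing to the limit in \eqref{key2} gives, for $\lambda,\lambda'\in\U$,
$$|y(0,\lambda)-y(0,\lambda')-2(\alpha-\alpha')t|\le C+C|\lambda-\overline{\lambda'}|(\beta\beta')^{-1/2}.$$
Using this for the pairs $(\lambda,i|\lambda|)$ and $(i|\lambda|,i\beta_0)$ we obtain \eqref{tframe}.
\end{proof}

To prove Theorem \ref{th1} we rescale to $\ell=1$ and take $r=1$. Then \eqref{A} holds by \eqref{prod}. Smooth approximations exist, by rounding the corners and dilating. For large $n$ define
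$$s_n(t)=\int_0^1\big(y_n(0,x,i\beta_0)-y_n(t,x,i\beta_0)\big)\,dx.$$
Since $y_n-x$ is periodic, $\int_0^1y_n(t,x+s_n(t),i\beta_0)\,dx$ does not depend on $t$. By \eqref{Fa}, $y_n(t,s_n(t),i\beta_0)$ is bounded.

Let $t_n\to t$. By Proposition \ref{compact}, every subsequence of $\Phi_n(t_n,\cdot+s_n(t_n),\cdot)$ has a further subsequence converging to a $t$-frame. For this frame, $\int_0^1y(x,i\beta_0)\,dx$ has the same value as for the frame of $\chi_0$. By Lemma \ref{unique} there is only one such $t$-frame, which we call $\Phi(t)$. It does not depend on the approximation.

So the whole sequence converges, for every choice of $t_n\to t$. This means that the convergence is locally uniform in $t$ and that the limit is continuous. The same holds for the tangents in $L^2$. Set $\chi=\chi_0(0)+2\Phi_\lambda|_{\lambda=0}$. The identity \eqref{weak} holds for smooth solutions and is invariant under shifts, so it passes to the limit. \qed

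\section{Proof of the first two parts of Theorem \ref{th2}}\label{s4}

\subsection{Construction of the solution}
For the regular polygon we take $r=e^{\theta e_3/2}$, and we write $r^s=e^{s\theta e_3/2}$. Then
$$L(\lambda)=r^{1/2}e^{\lambda e_1/2}r^{1/2}=\cos(\lambda/2)\,r+\sin(\lambda/2)\,e_1,\qquad\tfrac12\tr L=\cos\tfrac\theta2\cos\tfrac\lambda2.$$
In particular $L(\lambda+2\pi)=-L(\lambda)$. The point $\frac12\tr L$ lies on the ellipse with foci $\pm1$ and major semi-axis $\cosh\gamma$. It also lies on the ellipse with foci $\pm\cos\frac\theta2$ and major semi-axis $\cos\frac\theta2\cosh\frac\beta2$. Comparing minor axes gives $\cosh\gamma\ge\cos\frac\theta2\cosh\frac\beta2$. So \eqref{A} holds with $A=2$ for every $M\geq3$, and
\begin{equation}\label{small}
\delta(\lambda)\le C\theta^2/\beta\quad\text{on }\U.
\end{equation}

Let $\chi_n$ be a symmetric approximation. By uniqueness of smooth solutions, both symmetries persist in time. Omitting the index $n$, the reflection gives
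\begin{equation}\label{refl}
T(t,-x)=e_1T(t,x)e_1^{-1},\qquad\Phi(t,-x,-\lambda)=e_1\Phi(t,x,\lambda)e_1^{-1},
\end{equation}
and thus $e_1L(\lambda)e_1^{-1}=L(-\lambda)^{-1}$. Take $x=0$ and $\lambda=i\beta\in\U$, so that $-\lambda=\bar\lambda$. Conjugation by $e_1$ then sends $L$ to $L^*$, $P_+$ to $P_+^*$, and $\Phi$ to $(\Phi^*)^{-1}$. Hence $\|P_+\Phi\|=\|\Phi^{-1}P_+\|=\|P_-\Phi\|$. By \eqref{Fb}, $2|\rho|\le\log(\sinh(\beta/2)/\sinh\gamma)$, and so
\begin{equation}\label{center}
|y(t,0,i\beta)|\le C\delta(i\beta).
\end{equation}

Thus Proposition \ref{compact} applies with $s_n=0$. Every limit is a $t$-frame which is \emph{centered}, meaning that $y(0,i\beta)\to0$ as $\beta\to\infty$. By Lemma \ref{unique} and \eqref{Fa} there is only one centered $t$-frame. We call it $\Phi(t)$ from now on. As in \S\ref{s3}, $\Phi_n\to\Phi$ locally uniformly and the tangents converge in $L^2_{loc}$, locally uniformly in time. This proves (i), with $X_M=2\Phi_\lambda|_{\lambda=0}$.

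The relations \eqref{refl} and \eqref{center} pass to the limit. So does \eqref{key2}, whenever $\delta,\delta'<\frac12$. Taking $\lambda'=i\beta$ in it we get
\begin{equation}\label{growth}
\rho(t_0+h,0,\lambda)-\rho(t_0,0,\lambda)=\alpha\beta h+O(1+|h\lambda|)\quad\text{on }\U.
\end{equation}

\subsection{The Galilean symmetry}
We write $\omega=4\pi t$ and $g_k(x)=\Phi(t,x,2\pi k)\in SU(2)$.

\begin{lemma}
For all $k\in\Z$,
\begin{equation}\label{Gal}
\Phi(t,x,\lambda+2\pi k)=\Phi(t,x+k\omega,\lambda)g_k(x),\qquad T(t,x+k\omega)=g_k(x)T(t,x)g_k(x)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
By iteration it is enough to treat $k=1$. Define $\Psi$ by
$$\Psi(x+\omega,\lambda)=\Phi(t,x,\lambda+2\pi)g_1(x)^{-1}.$$
We have $L(\lambda+2\pi)=-L(\lambda)$ and $g_1(x+1)=-rg_1(x)r^{-1}$. Hence $\Psi$ is a frame, whose tangent at $x+\omega$ is $(g_1Tg_1^{-1})(x)$. Its function $y$ at $(0,\lambda)$ equals
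$$y(t,-\omega,\lambda+2\pi)=y(t,0,\lambda+2\pi)-4\pi t+O(1/\beta),$$
so $\Psi$ is a $t$-frame.

By \eqref{growth} and Lemma \ref{frames}, $\rho(t,0,\lambda)-\alpha\beta t$ is the sum of a bounded function and a harmonic function which is $O(|\lambda|)$. The gradient of the latter is bounded on the discs $|\lambda-i\beta|\le\beta/4$ for large $\beta$. Hence $\rho(t,0,i\beta+2\pi)=2\pi\beta t+O(1)$, and $y(t,0,i\beta+2\pi)\to4\pi t$. So $\Psi$ is centered, and $\Psi=\Phi(t)$.
\end{proof}

\subsection{Rational times}
Let $\omega=a/q$ and $G=r^{-a}g_q$. By \eqref{Gal} and \eqref{twist}, $G(x)$ commutes with $T(x)$ almost everywhere. Moreover $G'=\pi qGT$. Write $G=G_0+\vec G$, with $G_0\in\R$ and $\vec G\in\R^3$. Then $\vec G$ is parallel to $T$, and $\vec G'=\pi qG_0T$.

On a component $I$ of $\{\vec G\ne0\}$ the direction of $\vec G$ is therefore constant, and $T$ is constant up to sign. For an interval $I'\subset I$ of length at most $1$, this gives $\gamma\le\frac\beta2(1-|I'|+|\int_{I'}T|)$. By \eqref{A}, $T$ must be constant on $I$. Solving $G'=\pi qGT$, we see that $|I|=1/q$ and that $G=\pm T$ at the midpoint of $I$. The set $\{\vec G=0\}=\{G=\pm1\}$ has measure zero, because $G'\neq0$ almost everywhere. So the components are adjacent, and $X_M(t)$ is a polygon with sides of length $1/q$.

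By \eqref{twist} and \eqref{Gal}, the turning angles are invariant under $x\mapsto x+1$ and $x\mapsto x+a/q$. Hence they are all equal, and \eqref{prod} gives $\cos^q(\theta_q/2)=\cos(\theta/2)$.

The set of vertices is invariant under $x\mapsto-a-x$, so $-a/2$ is either a vertex or a midpoint. Suppose that it is a midpoint, with tangent $v$. Then $T(a/2)=e_1ve_1^{-1}=r^avr^{-a}$, so $v$ commutes with the unit vector $r^{-a}e_1$. Thus $v=\pm r^{-a}e_1$ and $g_q(-a/2)=\pm r^av=\pm e_1$. By \eqref{refl}, $g_{-q}(a/2)=g_q(-a/2)$, so the product of these two matrices is $-1$. But \eqref{Gal} with $k=q$ and $\lambda=-2\pi q$ says that this product is $1$. Hence $-a/2$ is a vertex.

\subsection{Periodicity in time}
Let $\Lambda=-\log\cos\frac\theta2$. Remove from $\mathbb C$ the vertical slits
$$\Sigma_k=\{2\pi k+i\beta:\ \cos\tfrac\theta2\cosh\tfrac\beta2\le1\},\qquad k\in\Z.$$
On the complement define a holomorphic function $\varphi$ by $\varphi(\pi)=\pi/2$ and
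\begin{equation}\label{phi}
\cos\varphi=\cos\tfrac\theta2\cos\tfrac\lambda2,\qquad\sin\varphi=\sin\tfrac\lambda2\,\big(1+\sin^2\tfrac\theta2\cot^2\tfrac\lambda2\big)^{1/2},
\end{equation}
with the principal square root. It is single valued, because $e^{i(\varphi-\lambda/2)}$ is a nonvanishing holomorphic function of $\zeta=e^{i\lambda}$ on the Riemann sphere minus a segment, which is simply connected. The function $\varphi$ is odd, and $\gamma=\Im\varphi$ for $\beta>0$. Across $\Sigma_k$, $\sin\varphi$ changes sign and the two boundary values of $\varphi$ add up to $2\pi k$.

At $\zeta=0$ and $\zeta=\infty$ we have $\varphi-\lambda/2=\mp i\Lambda$ and $\cot\varphi=\mp i$. So $2\Lambda\cot\varphi-2\varphi+\lambda$ vanishes at both points. Its primitive $W(\lambda)$ is therefore a bounded holomorphic function of $\zeta$, and it is even in $\lambda$. Set $\Omega=2\lambda\varphi-\lambda^2/2+W$, with the constant chosen so that $\Omega(0^\pm)=0$. Then
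$$\Omega'=2\lambda\varphi'+2\Lambda\cot\varphi,\qquad\Omega(\lambda+2\pi)=\Omega(\lambda)+4\pi\varphi(\lambda)+2\pi^2.$$
The first formula shows that the two boundary values of $\Omega$ on $\Sigma_k$ have a constant sum. By the second, this sum is $4\pi^2k^2$.

Let $Q=(L-\cos\varphi)/\sin\varphi$, so that $Q^2=-1$, and put
$$\Xi=\cos(\Omega/2\pi)+Q\sin(\Omega/2\pi).$$
This function has no jump across the slits, and its singularities at their ends are removable. It is entire of finite order, it is unitary on $\R$, it commutes with $L$, and $\Xi(0)=1$. On $\U$,
$$P_+\Xi=e^{-i\Omega/2\pi}P_+,\qquad\Im\Omega=2\alpha\gamma+2\beta\,\Re(\varphi-\lambda/2)+O(1)=2\alpha\gamma+O(1).$$
So $\Xi\Phi(t)$ is a centered $(t+\frac1{2\pi})$-frame, and it equals $\Phi(t+\frac1{2\pi})$. Finally $\varphi(0^+)=\theta/2$ and $Q(0^+)=e_3$, whence $2\Xi'(0)=\frac1{2\pi}4\Lambda\cot(\theta/2)\,e_3$. This completes the proof of (ii). \qed

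\section{Proof of the third part of Theorem \ref{th2}}\label{s5}

In this section constants may depend on $M$. By (ii), $\theta_q$ is comparable to $q^{-1/2}$, and $x=0$ is a vertex at the time $a/(4\pi q)$ exactly when $aq$ is even. By symmetry, $z(t)$ is orthogonal to $e_1$.

\subsection{A Weyl-type bound for the tangent}

\begin{lemma}\label{Weyl}
Let $\kappa\ge\max(q,2\beta_0)$ and $d=|4\pi t-a/q|\le20/(q\kappa)$. Put $\eps=(q+q\kappa^2d)^{-1/2}$. There is $v\in\{e_1,-e_1\}$ such that, for $0<\beta\le\kappa$,
$$\int_{-1/\kappa}^{1/\kappa}|T(t,x)-v|^2dx\le\frac{C\eps^2}\kappa,\qquad\int_\R e^{-\beta|x|/2}|T(t,x)-v|\,dx\le\frac{C\eps\kappa}{\beta^2}.$$
\end{lemma}

\begin{proof}
For an interval $I$ of length $2/\kappa$ let $\mathcal O(I)=\min_{|v|=1}\int_I|T-v|^2$. Let $N$ correspond to $\lambda=i\kappa$. Since $|N_x|\le\kappa|T-N|$, we have $\mathcal O(I)\le C\int_I|T-N|^2$.

For a constant $v$, the derivative of $g_kvg_k^{-1}$ has modulus at most $2\pi|k||T-v|$. By \eqref{Gal}, it follows that $\mathcal O(I)\le C\mathcal O(I+k\omega)$ for $|k|\le\kappa$. Sum over $0\le k\le\kappa$ and use \eqref{delta}:
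$$\kappa\,\mathcal O(I)\le Cm\int_0^1|T-N|^2\le\frac{Cm}\kappa,\qquad m=\#\{|k|\le\kappa:\operatorname{dist}(k\omega,\Z)\le2/\kappa\}.$$
The integers counted by $m$ satisfy $\operatorname{dist}(ka/q,\Z)\le22/q$, so they lie in a bounded number of classes modulo $q$. In each class the points $k\omega$ form, modulo $1$, a progression with step $qd$, at most $3\kappa/q$ terms, and bounded total length. Hence $m\le C\min(\kappa/q,1/(\kappa qd))\le C\kappa\eps^2$. This gives $\mathcal O(I)\le C\eps^2/\kappa$.

For $I=[-1/\kappa,1/\kappa]$ the mean of $T$ is parallel to $e_1$, by \eqref{refl}. So the minimum is attained at $v=\pm e_1$. Comparing the minimizers on overlapping intervals gives $\int_{I+j/\kappa}|T-v|\le C\eps(1+|j|)/\kappa$. Summing over $j\in\Z$ gives the second bound.
\end{proof}

\subsection{Upper bounds for the increments}
Given $t_0$ and $t=t_0+h$, set
$$K(\lambda)=\Phi(t_0,0,\lambda)^{-1}\Phi(t,0,\lambda),\qquad P^t_\pm=\Phi(t,0,\lambda)^{-1}P_\pm\Phi(t,0,\lambda).$$
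Then $K(0)=1$ and $2K'(0)=z(t)-z(t_0)$. By \eqref{refl}, $K(-\lambda)=e_1K(\lambda)e_1^{-1}$, so $K_\perp$ is odd. On $\U$ we split $K=K_++K_-$, with $K_\pm=P_\pm^{t_0}K=KP_\pm^t$. By \eqref{Fc} and \eqref{growth},
\begin{equation}\label{Kpm}
\log\|K_\pm\|=\pm\alpha\beta h+O(1+|h\lambda|).
\end{equation}

Let $\lambda\in\U$, let $w$ be the dominant Floquet solution at time $t$, and let $v$ be any unit vector. Then
$$(w\Pi_{-v})_x=\tfrac{i\lambda}2w\Pi_{-v}+\tfrac\lambda2w(T-v)\Pi_{-v}.$$
By \eqref{Fa}, $|w(x)|\le C|w(0)|$ for $x\le0$. Integrating from $-\infty$ we obtain
\begin{equation}\label{left}
\tfrac12|N(0)-v|=\frac{|w(0)\Pi_{-v}|}{|w(0)|}\le C|\lambda|\int_{-\infty}^0e^{\beta x/2}|T-v|\,dx.
\end{equation}
By \eqref{Fc}, the same argument applies on $x\geq0$ to the other Floquet solution and $\Pi_v$. Since $P^t_+-\Pi_v=P^t_+\Pi_{-v}-P^t_-\Pi_v$, we get
\begin{equation}\label{proj}
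\|P^t_+-\Pi_v\|\le C|\lambda|\int_\R e^{-\beta|x|/2}|T(t,x)-v|\,dx.
\end{equation}

\begin{lemma}\label{Cauchy}
Let $\kappa\ge2\beta_0$, $\kappa|h|\le1$ and $\eps\ge1/\kappa$. Assume that for some $v,v'\in\{e_1,-e_1\}$ and all $\beta\in[\beta_0,\kappa]$,
$$\int_\R e^{-\beta|x|/2}\Big(|T(t,x)-v'|+e^{2\kappa\beta|h|}|T(t_0,x)-v|\Big)dx\le\frac{\eps\kappa}{\beta^2}.$$
Then $|z(t)-z(t_0)|\le C\eps/\kappa$. If moreover $\kappa^2|h|\le1$, then $\|K_\perp\|\le C\eps$ for $|\lambda|\le\kappa/2$.
\end{lemma}

\begin{proof}
Consider the entire function $G=e^{ih\lambda^2/2}\,\Pi_vK\Pi_{-v'}$, whose norm is even in $\lambda$. For $|\lambda|=\kappa$ and $\beta\ge\beta_0$, \eqref{Kpm} and \eqref{proj} give
$$\|G\|\le C\|P^t_+-\Pi_{v'}\|+Ce^{2|\alpha\beta h|}\|P_+^{t_0}-\Pi_v\|\le C\eps\kappa^2/\beta^2.$$
By \eqref{Kpm}, $e^{-h^2\lambda^2}K$ is bounded by a constant on the lines $\beta=\pm\beta_0$. By Phragm\'en--Lindel\"of, the same bound holds between them. So $\|G\|\le C$ for $|\lambda|=\kappa$ and $|\beta|\le\beta_0$, and the bound $C\eps\kappa^2/\beta^2$ holds on the whole circle. On this circle $|1-\lambda^2/\kappa^2|=2|\beta|/\kappa$. The maximum principle applied to $(1-\lambda^2/\kappa^2)^2G$ yields $\|G\|\le C\eps$ for $|\lambda|\le\kappa/2$.

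If $v'=-v$, then $\|G(0)\|=1$, so $\eps$ is bounded below. In that case the hypothesis also holds with $v'=v$ and $C\eps$ in place of $\eps$. We may thus assume $v'=v$. Then $2\|G'(0)\|=|z(t)-z(t_0)|$, and Cauchy's estimate gives the first claim. The second follows from the bound on $G$ and the relation $K_{21}(\lambda)=-\overline{K_{12}(\bar\lambda)}$.
\end{proof}

We apply this lemma in two ways. First let $\kappa\ge\max(q,2\beta_0)$, $d=|4\pi t_0-a/q|\le1/(q\kappa)$ and $|h|\le\kappa^{-2}$. Lemma \ref{Weyl} applies at both times, with comparable values of $\eps\geq c\kappa^{-1/2}$. Hence
\begin{equation}\label{U1}
\kappa\,|z(t)-z(t_0)|+\sup_{|\lambda|\le\kappa/2}\|K_\perp\|\le C(q+q\kappa^2d)^{-1/2}.
\end{equation}

Next let $4\pi t_0=a/q$ with $aq$ odd. We claim that, for a small $c>0$,
\begin{equation}\label{U2}
|z(t)-z(t_0)|\le C(q|h|)^{3/2}\qquad\text{if }|h|\le c/q^2.
\end{equation}
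Take $\kappa=1/(16q|h|)$, which is at least $2\beta_0q$. Lemma \ref{Weyl} applies at time $t$, with $\eps\le C\kappa^{-1/2}$. At time $t_0$ the point $x=0$ is a midpoint, so $T(t_0,x)=v\in\{e_1,-e_1\}$ for $|x|<1/(2q)$. For larger $|x|$ we have $|T(t_0,x)-v|\le C\sqrt q\,|x|$ and $e^{2\kappa\beta|h|}\le e^{\beta|x|/4}$. So the second term in the hypothesis of Lemma \ref{Cauchy} contributes at most $C\sqrt q/\beta^2\le C\kappa^{1/2}/\beta^2$. The lemma applies with $\eps=C\kappa^{-1/2}$, and \eqref{U2} follows.

\subsection{A lower bound at the vertices}

\begin{lemma}\label{lower}
There is $c>0$ such that, if $4\pi t_0=a/q$ with $aq$ even and $0<h\le c/q^2$, then
$$\Delta:=\max_{t_0\le t'\le t_0+h}|z(t')-z(t_0)|\ge c\sqrt{h/q}.$$
\end{lemma}

\begin{proof}
We shall choose first a large $R$, then a large integer $m$, and finally a small $c$. Let $\lambda=Rh^{-1/2}e^{3\pi i/4}$. By \eqref{Kpm}, $\|K_\pm(\lambda)\|$ is comparable to $e^{\mp R^2/2}$.

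Lemma \ref{Weyl} applies at all times in $[t_0,t_0+h]$, with $\kappa=|\lambda|$ and $\eps\le q^{-1/2}$. The same $v$ can be used at all these times. For large $q$ this follows from the continuity in time of the mean of $T$. For bounded $q$ either sign will do, after enlarging $C$. By \eqref{proj} and $K_+=P_+^{t_0}K_+P_+^t$,
$$\|(K_+)_\perp\|\le Cq^{-1/2}e^{-R^2/2}.$$

Now let $w=(w_1,w_2)$ be the dominant Floquet solution at $(t_0,0)$, normalized by $|w|=1$. The vector $v_-=T(t_0,0^-)$ satisfies $|v_-\wedge e_1|=\sin(\theta_q/2)$, by \eqref{refl}. Also $|T(t_0,x)-v_-|\le C\sqrt q\,|x|$ for $x<0$. By \eqref{left}, $|N-v_-|\le C\sqrt q/\beta\le C\sqrt{c/q}$. For small $c$ we deduce
$$2|w_1w_2|=|N\wedge e_1|\ge\tfrac12\sin(\theta_q/2).$$
Since $wK_-=0$, the columns of $K_-$ are multiples of $(w_2,-w_1)$. Hence $\sqrt2\,\|(K_-)_\perp\|\ge|w_1w_2|\,\|K_-\|$. We can therefore fix $R$ so large that
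\begin{equation}\label{big}
\|K_\perp(\lambda)\|\ge q^{-1/2}.
\end{equation}

Divide $[t_0,t_0+h]$ into $m\ge4R^2$ equal parts, and factor $K=K^1\cdots K^m$ accordingly. For small $c$, \eqref{U1} applies to each factor with $\kappa=(m/h)^{1/2}$. So $K^j_\perp$ is bounded by $Cq^{-1/2}$ on the disc of radius $\kappa/2$. It is odd, and its derivative at $0$ has norm at most $\Delta$. Hence
$$\|K^j_\perp(\lambda)\|\le|\lambda|\Delta+Cq^{-1/2}R^3m^{-3/2}.$$
Expand $2K_\perp=K-e_1Ke_1^{-1}$ as a telescoping sum over the factors. By \eqref{Kpm}, the partial products have norm at most $Ce^{R^2/2}$. Together with \eqref{big} this gives
$$q^{-1/2}\le C_R\big(mh^{-1/2}\Delta+q^{-1/2}m^{-1/2}\big).$$
We conclude by choosing $m\ge4C_R^2$.
\end{proof}

\subsection{The H\"older exponents}
Let $\omega_0=4\pi t_0$. If $\omega_0=a/q$ with $aq$ even, the exponent is $\frac12$, by \eqref{U1} and Lemma \ref{lower}.

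If $\omega_0=a/q$ with $aq$ odd, \eqref{U2} shows that the exponent is at least $\frac32$, the polynomial being constant. There are fractions with $a'q-aq'=1$ and $q'\to\infty$, and for them $a'q'$ is even. By Lemma \ref{lower}, $z$ oscillates by at least $c\,q'^{-3/2}$ within distance $C/q'$ of $t_0$. So the exponent is $\frac32$.

Let $\omega_0$ be irrational, and put $d_j=|\omega_0-a_j/q_j|=q_j^{-\tau_j}$. If $a_jq_j$ is even, Lemma \ref{lower} shows that $z$ oscillates by at least $c\,d_j^{1/2+1/(2\tau_j)}$ within distance $Cd_j$ of $t_0$. So the exponent is at most $H(\omega_0)$.

For the converse let $|h|=\kappa^{-2}$ be small. Choose $j$ with $q_j\le\kappa<q_{j+1}$, so that $d_j\le1/(q_j\kappa)$. There are two cases.
\begin{itemize}
\item $a_jq_j$ is even. Then $q_j+q_j\kappa^2d_j\ge\max(q_j,\kappa^2q_j^{1-\tau_j})\ge\kappa^{2/\tau_j}$. By \eqref{U1}, $|z(t)-z(t_0)|\le C|h|^{1/2+1/(2\tau_j)}$.
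\item $a_jq_j$ is odd. Both times are within $C/(q_j\kappa)$ of $a_j/(4\pi q_j)$. If $\kappa/q_j$ exceeds a large constant, we apply \eqref{U2} twice. Otherwise we apply \eqref{U1}. In both situations $|z(t)-z(t_0)|\le C\kappa^{-3/2}=C|h|^{3/4}$.
\end{itemize}
Since $H(\omega_0)\le\frac34$, the exponent equals $H(\omega_0)$. The spectrum now follows from \eqref{spec}.

\subsection{The multifractal formalism}
By (ii), $z$ is periodic up to a linear term. Let $h=\kappa^{-2}$. By Dirichlet's theorem, every $4\pi t_0$ is within $1/(q\kappa)$ of some $a/q$ with $q\le\kappa$. So \eqref{U1} shows that $z\in C^{1/2}$, and that
$$\int_0^{1/2\pi}|z(t_0+h)-z(t_0)|^4dt_0\le\frac C{\kappa^4}\sum_{q\le\kappa}q\int_\R\frac{ds}{q^2(1+\kappa^2|s|)^2}\le Ch^3\log\frac1h.$$
Thus $\eta_z(4)\ge3$. H\"older's inequality on the Littlewood--Paley blocks shows that $\eta_z$ is concave and that $\eta_z(p)\ge\min(\frac{3p}4,1+\frac p2)$.

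For $p\geq4$, the embedding $B^s_{p,\infty}\subset C^{s-1/p}$ and the exponent $\frac12$ at $t=0$ give $\eta_z(p)\le1+\frac p2$. For $p<4$ we use Jaffard's inequality \cite{Ja2}: if $f\in B^s_{p,\infty}$ with $s>1/p$, then $d_f(H)\le p(H-s)+1$. Since $d_z(\frac34)=1$, it gives $\eta_z(2)\le\frac32$. The function $\eta_z(p)-\frac{3p}4$ is concave and nonnegative on $(0,4)$, and it vanishes at $p=2$. Hence it vanishes identically there. For $H\in[\frac12,\frac34]$ the infimum in \eqref{FP} is then attained at $p=4$, and equals $4H-2$. This proves (iii). \qed

\section{Proof of the last part of Theorem \ref{th2}}\label{s6}

For $\mu\in\R$ we define
\begin{equation}\label{helix}
X_M^\mu(t,x)=2(\Phi_\lambda\Phi^{-1})(t,x-2\mu t,\mu).
\end{equation}
For a smooth solution and real $\lambda$, \eqref{Lax} shows that $V=2\Phi_\lambda\Phi^{-1}$ satisfies $V_x=\Phi T\Phi^{-1}$ and $V_t=V_x\wedge V_{xx}+2\lambda V_x$. So $X_M^\mu$ is a locally uniform limit of smooth solutions of \eqref{BF}. At $t=0$, along each side $\Phi$ is multiplied by $e^{\mu T_0/2}$. This fixes the tangent and turns the binormal by $\mu$. Hence $X_M^\mu(0)$ is the helical polygon of the statement.

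From now on $M$ is large. All error terms are uniform in $M$ and locally uniform in $(t,x,\lambda)$. Put
$$E(t,x,\lambda)=e^{(\lambda x+\lambda^2t)e_1/2},\qquad E_k=E(t,x,2\pi k),\qquad\mathcal L=\Phi^{-1}L\Phi.$$
Let $\Gamma$ be a circle $|\lambda|=R$, with $R$ an arbitrary odd multiple of $\pi$.

\begin{lemma}\label{zero}
We have $\mathcal L=e^{\lambda e_1/2}+O(\theta)$, $\Phi_\perp=O(\theta)$ and $\Phi_\parallel=E+O(\theta^2)$.
\end{lemma}

\begin{proof}
At $\lambda=i\beta_0$, \eqref{delta} and \eqref{small} give $\int_0^1|T-N|^2=O(\theta^2)$, and $|N_x|\le\beta_0|T-N|$. So on a bounded symmetric interval, $T(t)$ is within $O(\theta)$ in $L^2$ of a constant unit vector. By \eqref{refl} this vector can be taken to be $\pm e_1$, and by continuity in $t$ it is $e_1$. Since $\mathcal L=\Phi(t,x,\lambda)^{-1}\Phi(t,x+1,\lambda)r$, the first claim follows.

Let $\lambda\in\Gamma$ with $\beta>0$. On $\Gamma$, $|\sin(\lambda/2)|$ is bounded below. So both $P_\pm$ and $\Phi^{-1}P_\pm\Phi$ are equal to $\Pi_{\pm e_1}+O(\theta)$. Near $\Gamma$, the holomorphic function $\varphi-\lambda/2$ of \eqref{phi} is $O(\theta^2)$, and it is real on the real axis. Hence $\delta(\lambda)=O(\theta^2)$. We apply \eqref{key2} with $\lambda'=i\beta_0$, together with \eqref{center} and \eqref{Fa}. This gives $y=x+2\alpha t+O(\theta^2)$, and so
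$$\rho=\log|E_{11}|+O(\theta^2).$$
By the identity in \eqref{Fb}, both $P_+\Phi$ and $P_-\Phi$ are bounded. Writing $\Phi=\sum_\pm P_\pm(P_\pm\Phi)(\Phi^{-1}P_\pm\Phi)$, we find $\Phi_\perp=O(\theta)$. It follows that $|\Phi_{11}|=e^\rho+O(\theta^2)$ and $\Phi_{11}\Phi_{22}=1+O(\theta^2)$.

Using the symmetry $\lambda\mapsto\bar\lambda$, we get $\Phi_\perp=O(\theta)$ and $\log|\Phi_{11}/E_{11}|=O(\theta^2)$ on all of $\Gamma$. By the maximum principle, $\Phi_\perp=O(\theta)$ and $\Phi_{11}\Phi_{22}=1+O(\theta^2)$ inside $\Gamma$. So $\log(\Phi_{11}/E_{11})$ is holomorphic in the disc, vanishes at $0$, and has real part $O(\theta^2)$. By the Borel--Carath\'eodory inequality it is $O(\theta^2)$ on smaller discs.
\end{proof}

\begin{lemma}\label{samples}
Uniformly in $k\in\Z$,
$$B_k:=(g_k^{-1}e_3g_k)_\perp=E_k^{-2}e_3+O(\min(1,k^2\theta^2)).$$
\end{lemma}

\begin{proof}
The cases $k=0$ and $|k|\theta>1$ are trivial, and by \eqref{refl} we may assume $k\geq1$. Let $g(x)=r^{-x-\omega}g_1(x)r^x$. Both $g$ and $E(t,\cdot,2\pi)$ change sign under $x\mapsto x+1$. So Lemma \ref{zero} gives $g_\perp=O(\theta)$ and $g_\parallel=E(t,\cdot,2\pi)+O(\theta^2)$ on the whole real line. By \eqref{Gal},
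$$G:=r^{-x-k\omega}g_k(x)=g(x+(k-1)\omega)\cdots g(x+\omega)g(x)\,r^{-x}.$$
Also $\prod_{j=0}^{k-1}E(t,x+j\omega,2\pi)=E_k$. Expanding the product, we get $G_\perp=O(k\theta)$ and $G_\parallel=E_k+O(k^2\theta^2)$. Since $r$ commutes with $e_3$, we have $B_k=(G^*e_3G)_\perp$. The terms of $G^*e_3G$ which are linear in $G_\perp$ are diagonal, and the lemma follows.
\end{proof}

The function $\mathcal L_\perp$ is entire in $\lambda$ and $\|\mathcal L_\perp\|\le e^{|\beta|/2}$. At $\lambda=2\pi k$ it equals $(-1)^k\sin(\theta/2)B_k$. So $\mathcal L_\perp/\sin(\lambda/2)$ is bounded on the circles $\Gamma$, uniformly in $R$, and it has residue $2\sin(\theta/2)B_k$ at $2\pi k$. We expand it in partial fractions and use Lemma \ref{samples}. Since $\sum_{k\ne0}k^{-2}\min(1,k^2\theta^2)=O(\theta)$, on $\Gamma$ we get
$$\frac{\mathcal L_\perp}{\sin(\lambda/2)}=C_0+\theta S+O(\theta^2),\qquad S=\frac{e_3}\lambda+\sum_{k\ne0}\Big(\frac1{\lambda-2\pi k}+\frac1{2\pi k}\Big)E_k^{-2}e_3,$$
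where $C_0$ is a matrix independent of $\lambda$.

Now take the off-diagonal part of $\Phi\mathcal L=L\Phi$. By Lemma \ref{zero},
$$2\sin(\lambda/2)\,e_1\Phi_\perp=E\mathcal L_\perp-L_\perp E+O(\theta^2),\qquad L_\perp=\sin\tfrac\theta2\cos\tfrac\lambda2\,e_3.$$
Hence $Z=\Phi_\perp E^{-1}$ satisfies, on $\Gamma$,
\begin{equation}\label{Z}
2e_1Z=E^2C_0+\theta\big(E^2S-\tfrac12\cot(\lambda/2)\,e_3\big)+O(\theta^2).
\end{equation}
The expression in parentheses is entire, since its poles cancel. So \eqref{Z} holds inside $\Gamma$, and by Cauchy's estimates it can be differentiated in $\lambda$.

Put $\tilde x=x+2\lambda t$. From $\Phi=(1+Z)E+O(\theta^2)$ we obtain
$$2\Phi_\lambda\Phi^{-1}=\tilde xe_1+2(\partial_\lambda-\tilde xe_1)Z+O(\theta^2).$$
Since $(\partial_\lambda-\tilde xe_1)E^2=0$, the matrix $C_0$ drops out. For $\lambda\notin2\pi\Z$ we are left with
$$2\Phi_\lambda\Phi^{-1}=\theta\sum_{k\in\Z}\frac{e_1E^2E_k^{-2}e_3}{(\lambda-2\pi k)^2}+F(\lambda,\tilde x)+O(\theta^2),$$
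where $F$ depends on $(t,x)$ only through $\tilde x$.

Evaluate this at $(t,x-2\mu t,\mu)$. Then $\tilde x=x$ and $E^2E_k^{-2}=e^{-(\xi_kx+\xi_k^2t)e_1}$, with $\xi_k=2\pi k-\mu$. Subtracting the value at $t=0$ gives
$$X_M^\mu(t,x)-X_M^\mu(0,x)=\theta\sum_{k\in\Z}\int_0^te^{-(\xi_kx+\xi_k^2s)e_1}e_3\,ds+O(\theta^2).$$
By continuity this also holds for $\mu\in2\pi\Z$. As $e^{-\phi e_1}e_3=(0,\sin\phi,\cos\phi)$ and $\theta=2\pi/M$, this is (iv). \qed

\end{document}
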